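\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\MM}{\mathbb M}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\numberwithin{equation}{section}

\begin{document}

\title{Almost isometries on noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\le p<\infty$, $p\ne2$. Let $\cM$ be an Araki--Woods factor, such as a matrix algebra, $B(\ell_2)$, or a hyperfinite factor of type $II$ or $III_\lambda$, $0<\lambda\le1$. Let $\cN$ be any von Neumann algebra. We prove that every almost isometric embedding of $L_p(\cM)$ into $L_p(\cN)$ is close in operator norm to an isometry with values in an amplification of $L_p(\cN)$, and that its range is almost contractively complemented. If the embedding is onto, then it is close to a surjective isometry, and $\cN\cong\cM$. The estimates depend only on $p$; for Schatten classes they do not depend on the dimension. These are noncommutative counterparts of theorems of Dor, Schechtman and Alspach.
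\end{abstract}

\maketitle

\section{Introduction}

This paper addresses the following question.

\begin{question}\label{q}
Let $p\ne2$. If a linear map $T:L_p(\cM)\to L_p(\cN)$ nearly preserves the norm, must it be near an isometry, with an estimate independent of the algebras?
\end{question}

Exact isometries are well understood. After the work of Banach \cite{Banach}, Lamperti \cite{Lamperti} and Kadison \cite{Kadison}, Yeadon \cite{Yeadon} showed that isometries of semifinite $L_p$-spaces are weighted Jordan $*$-monomorphisms. Type $III$ algebras were treated by Sherman \cite{Sherman} and by Junge, Ruan and Sherman \cite{JRS}. Huang and Sukochev \cite{HS} described the surjective isometries of order continuous symmetric operator spaces by means of hermitian operators. For later developments see \cite{FGHS,GH}, and for isometric embeddings of $L_p$-spaces into symmetric spaces see \cite{HJSZ}.

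For function spaces, these descriptions are known to be stable. Dor \cite{Dor} and Schechtman \cite{Schechtman} proved that almost isometric copies of $L_p$-spaces inside $L_p$ are well complemented. Alspach \cite{Alspach} then proved that almost isometric embeddings are perturbations of isometries. Benyamini \cite{Benyamini} obtained a similar result for spaces of continuous functions.

The closest noncommutative results known to us concern surjective maps between the algebras or their preduals. Ricard and Roydor \cite{RR} treated the completely bounded distance. Roydor \cite{Roydor} treated the Banach--Mazur distance under a cohomological hypothesis, building on the perturbation theory of Johnson \cite{Johnson}. For injective algebras, almost module maps between $L_p$-spaces were studied in \cite{AEGV}. We know of no earlier dimension-free answer to Question \ref{q} for embeddings, even of one Schatten class into another.

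Recall that an \emph{Araki--Woods factor} is a finite or countable tensor product of matrix algebras with respect to faithful states \cite{AW}. Every injective factor with separable predual that is not of type $III_0$ has this form \cite{Connes,Haagerup}. Our main result answers Question \ref{q} for these factors and for arbitrary targets.

\begin{theorem}\label{main}
Let $1\le p<\infty$, $p\neq2$, and $\delta>0$. There is $\varepsilon=\varepsilon(p,\delta)>0$ with the following property. Let $\cM$ be an Araki--Woods factor, let $\cN$ be any von Neumann algebra, and let $T:L_p(\cM)\to L_p(\cN)$ be a linear map such that
$$(1-\varepsilon)\norm{x}_p\le\norm{Tx}_p\le\norm{x}_p,\qquad x\in L_p(\cM).$$
Then the following hold.
\begin{enumerate}
\item There are a Hilbert space $\cH$ and a linear isometry $S:L_p(\cM)\to L_p(\cN\bar\otimes B(\cH))$ with $\norm{T-S}\le\delta$. Here $\cN$ is identified with the corner $\cN\otimes e_{00}$.
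\item There is a projection of norm at most $1+\delta$ from $L_p(\cN)$ onto the range of $T$.
\item If $T$ is surjective, then there is a surjective linear isometry $S:L_p(\cM)\to L_p(\cN)$ with $\norm{T-S}\le\delta$.
\end{enumerate}
\end{theorem}

No positivity or complete boundedness is assumed of $T$. For $p=1$, part (3) lies within the scope of the perturbation results mentioned above. Part (3) has the following consequence.

\begin{cor}\label{BM}
For $1\le p<\infty$, $p\ne2$, there is $\varepsilon_p>0$ such that if $\cM$ is an Araki--Woods factor, $\cN$ is a von Neumann algebra, and the Banach--Mazur distance between $L_p(\cM)$ and $L_p(\cN)$ is less than $1+\varepsilon_p$, then $\cN$ is $*$-isomorphic to $\cM$.
\end{cor}

By contrast, the $L_p$-spaces of the hyperfinite $III_\lambda$ factors, $0<\lambda\le1$, are mutually isomorphic \cite{HRS}. Corollary \ref{BM} separates them by a fixed Banach--Mazur distance, however close their parameters are.

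The proof starts, as in \cite{HS}, from an orthogonality relation for disjoint elements. In an ultraproduct, this relation splits $T$ into a multiplicative and an antimultiplicative part (Section \ref{s3}). Such a limit argument only controls boundedly many vectors at a time. The main difficulty is to find operators in $\cN$ that work for all vectors at once.

This is done in Proposition \ref{transfer}. It shows that the multiplicative part of $T$ on a family $(x_i)$ of arbitrary size is controlled by its value at the single vector $(\sum_i|x_i^*|^p)^{1/p}$. The proof compares $T$ with exact module maps, to which we apply trace inequalities of Epstein \cite{Epstein} ($p>2$) and of Carlen and Lieb \cite{CL} ($p<2$). A minimax argument then produces completely positive maps that implement the module structure, and these are dilated and averaged in Section \ref{s5}.

Our method does not reach non-injective $\cM$, for which we leave Question \ref{q} open.

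\section{Preliminaries}

Throughout, $1\le p<\infty$, $p\ne2$, $p'$ is the conjugate exponent and $q=p/2$. We write $\MM_n$ for the $n\times n$ matrices, $e_{kl}$ for the matrix units, and $S_p^n=L_p(\MM_n)$. The abbreviation u.c.p.\ stands for unital completely positive.

\subsection{Noncommutative $L_p$-spaces}
We use Haagerup's spaces $L_r(\cN)$, $0<r\le\infty$, with the functional $\tr$ on $L_1(\cN)$; see \cite{PX}. We write $x\perp y$ if $x^*y=xy^*=0$. The positive part of a self-adjoint element $a$ is denoted by $a^+$. We need four standard facts.
\begin{itemize}
\item[(P1)] If $r\le1$, then $\norm{\cdot}_r^r$ is subadditive.
\item[(P2)] We have $\norm{x+y}_p^p+\norm{x-y}_p^p=2\norm x_p^p+2\norm y_p^p$ if and only if $x\perp y$ \cite[Theorem A.1]{RX}. Hence isometries preserve the relation $\perp$.
\item[(P3)] If $0\le a\le b$ in $L_r$, $r<\infty$, and $\norm a_r=\norm b_r$, then $a=b$. Hence, if $c$ is a contraction and $\norm{cy}_p=\norm y_p$, then $c^*cy=y$. If moreover $c\ge0$, then $cy=y$.
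\item[(P4)] If two finite families in $L_p(\cN)$ satisfy $y_ky_l^*=y_k'y_l'^*$ for all $k,l$, then $y_k'=y_kw$ for one partial isometry $w\in\cN$ and all $k$. This follows from the polar decomposition of the two columns.
\end{itemize}

For a finite family $(x_i)$ in $S_p^n$ we put
$$\bar x=\Big(\sum_i|x_i^*|^p\Big)^{1/p},\qquad\text{so that}\qquad \norm{\bar x}_p^p=\sum_i\norm{x_i}_p^p .$$
The next lemma is a module form of the inequalities in \cite{Epstein,CL}. We include a proof by interpolation.

\begin{lemma}\label{ECL}
Let $\pi:\MM_n\to\cN$ be a $*$-homomorphism. Let $V:S_p^n\to L_p(\cN)$ be linear with $V(xb)=V(x)\pi(b)$. Then
$$\sum_i\norm{V(x_i)}_p^p\le\norm{V(\bar x)}_p^p\quad\text{if }p>2,\qquad \norm{V(\bar x)}_p^p\le\sum_i\norm{V(x_i)}_p^p\quad\text{if }p<2.$$
\end{lemma}

\begin{proof}
Multiplying on the right by unitaries, we may assume that $x_i=\rho_i^{1/p}$ with $\rho_i\ge0$. Put $\rho=\sum\rho_i$ and $c_i(\zeta)=\rho^{-\zeta}\rho_i^{\zeta}$, with powers taken on the supports.

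On the line $\operatorname{Re}\zeta=0$ each $c_i(\zeta)$ is a contraction. On the line $\operatorname{Re}\zeta=\frac12$ we have $\sum_ic_i(\zeta)c_i(\zeta)^*\le1$. So the map $y\mapsto(y\pi(c_i(\zeta)))_i$ is a contraction $L_\infty\to\ell_\infty(L_\infty)$ on the first line and $L_2\to\ell_2(L_2)$ on the second.

Pass to a $\sigma$-finite corner, and apply Stein interpolation in Kosaki's scale \cite{Kosaki}, choosing the embedding compatible with right multiplications. It follows that
\begin{equation}\label{int}
y\mapsto\big(y\pi(c_i(1/r))\big)_i\quad\text{is a contraction }L_r\to\ell_r(L_r),\qquad2\le r\le\infty.
\end{equation}
For $p>2$, take $r=p$ and $y=V(\bar x)$, and note that $\bar xc_i(1/p)=x_i$. For $p<2$, use the dual form of \eqref{int} with $r=p'$, and note that $\sum_ix_ic_i(1/p')^*=\bar x$.
\end{proof}

\subsection{Ultraproducts}
Fix a free ultrafilter $\cU$ on $\mathbb N$. We use the following theorem of Raynaud \cite{Raynaud}. Given von Neumann algebras $\cN_j$, there is a von Neumann algebra $\cN_\cU$ with
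$$\textstyle\prod_\cU L_r(\cN_j)=L_r(\cN_\cU),\qquad 0<r<\infty .$$
These identifications respect products, adjoints, positivity, powers and $\tr$. The $C^*$-ultraproduct $\prod_\cU\cN_j$ is $\sigma$-weakly dense in $\cN_\cU$, and we call its elements \emph{internal}. (The theorem is stated for ultrapowers; apply it to $\bigoplus_j\cN_j$.)

We omit the index $j$, and use one symbol for a bounded sequence and for its class. An identity holds \emph{in the limit} if it holds between classes. The symbol $o(1)$ denotes a quantity tending to $0$ along $\cU$. We constantly use the following observation. If $F_j:D_j\to L_r(\cN_j)$ are uniformly bounded functions, linear or not, then
\begin{equation}\label{unif}
F(x)=0\text{ in the limit for all sequences }x_j\in D_j\iff\sup_{x\in D_j}\norm{F_j(x)}_r=o(1).
\end{equation}
A bounded sequence of linear maps is an \emph{asymptotic isometry} if its ultraproduct is an isometry.

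\begin{lemma}\label{internal}
Let $y_1,\dots,y_k\in L_p(\cN_\cU)$ and let $c\in\cN_\cU$ be a contraction. There is an internal contraction $c'$ with $c'y_i=cy_i$ for all $i$. If $c\ge0$, one can take $c'\ge0$. The same holds for right multiplication.
\end{lemma}

\begin{proof}
By Kaplansky's density theorem, for each $s\in\mathbb N$ there is a sequence $(c_j^s)_j$ of (positive) contractions with $\norm{(c^s-c)y_i}_p<1/s$ for all $i$. Take $c_j'=c_j^{s(j)}$, where $s(j)\to\infty$ slowly enough along $\cU$.
\end{proof}

We also use the minimax theorem \cite{Fan} in the following form. Let $F_\alpha$ be uniformly bounded, convex, lower semicontinuous functions on a compact convex set. If every finite convex combination of the $F_\alpha$ is at most $\eta$ at some point, then there is one point at which all the $F_\alpha$ are at most $\eta$. It applies to the functions $c\mapsto\norm{cy-y'}_p^p$ and $c\mapsto\norm{yc-y'}_p^p$ on $\sigma$-weakly compact convex subsets of $\cN$.

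\subsection{Araki--Woods factors}\label{sAW}
Let $(\cM,\varphi)=\bigotimes_k(\MM_{n_k},\varphi_k)\ne\mathbb C$. Let $\cA_m$ be the tensor product of the first $m$ factors, and put
$$\cA=\bigcup_m\cA_m,\qquad X_m=\cA_m\varphi^{1/p},\qquad X=\bigcup_mX_m .$$
We call $m$ the \emph{level}. If $\cA_m=\MM_n$, then $X_m$ is isometric to $S_p^n$ as an $\cA_m$-bimodule. The space $X$ is dense in $L_p(\cM)$. Finite tensor products are included by letting $\cA_m$ be eventually constant.

Either $\cM=\MM_n$ with $2\le n\le7$, or some $\cA_m$ equals $\MM_n$ with $n\ge8$. Fix such an algebra $\MM_n$; from now on we only consider levels containing it. Write $1=f_1+\dots+f_8$, where the \emph{blocks} $f_l\in\MM_n$ are diagonal projections whose ranks differ by at most one. For each $l$, choose a self-adjoint permutation matrix $u_l$ with $u_lf_lu_l\perp f_l$. If $n\ge8$, the blocks have two more properties.
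\begin{itemize}
\item[(B1)] For each $l$ there are $v_1,\dots,v_{15}\in\MM_nf_l$ with $\sum_rv_rv_r^*=1$.
\item[(B2)] Any sum of two blocks is unitarily equivalent to a projection orthogonal to it.
\end{itemize}

\section{Isometries between ultraproducts}\label{s3}

In this section $T_j:L_p(\cM_j)\to L_p(\cN_j)$ is an asymptotic isometry, and the $\cM_j\neq\mathbb C$ are Araki--Woods factors. For any linear map $T$ we put
$$K(x,y)=Tx\,(Ty)^*\in L_q,\qquad K(x)=K(x,x).$$
We define $K_\pm$ from maps $T_\pm$ in the same way.

\begin{definition}
A \emph{splitting} of $T$ is a decomposition $T=T_++T_-$ into linear maps $L_p(\cM_\cU)\to L_p(\cN_\cU)$ such that, for all $x,y$ and all internal $b$,
\begin{align}
&T_+(x)\perp T_-(y),\label{S1}\\
&K_+(xb,y)=K_+(x,yb^*),\qquad T_+(bx)^*T_+(y)=T_+(x)^*T_+(b^*y),\label{S2}\\
&K_-(bx,y)=K_-(x,b^*y),\qquad T_-(xb)^*T_-(y)=T_-(x)^*T_-(yb^*).\label{S3}
\end{align}
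\end{definition}

The model examples are $T_+(x)=x$ and $T_-(x)=x^t$. At this stage we do not claim that $T_\pm$ are ultraproducts of linear maps.

\begin{proposition}\label{split}
The map $T$ has a splitting.
\end{proposition}

\begin{proof}
Suppose first that $\cM_j=\MM_n$, $n\le7$, along $\cU$. We use Yeadon's theorem for an arbitrary target \cite{Yeadon,JRS}. It gives $T(x)=whJ(x)$, where $J$ is a Jordan $*$-monomorphism, $h\in L_p(\cN_\cU)$ is positive and commutes with the range of $J$, and $w^*w=J(1)$ is the support of $h$. The multiplicative and antimultiplicative parts of $J$ give a splitting. So we may assume that (B1) and (B2) hold.

\textbf{Step 1.} For $a,b\in\cM_\cU$ put
$$\partial_aK(x,y)=K(ax,y)-K(x,a^*y),\qquad\partial'_bK(x,y)=K(xb,y)-K(x,yb^*).$$
If $f,e$ are projections, then $\partial_e'\partial_fK(x,y)$ equals
$$K(fxe,f^\perp ye^\perp)-K(fxe^\perp,f^\perp ye)-K(f^\perp xe,fye^\perp)+K(f^\perp xe^\perp,fye).$$
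Each term vanishes by (P2). By linearity and continuity,
\begin{equation}\label{mixed}
\partial_b'\partial_aK=\partial_a\partial_b'K=0,\qquad a,b\in\cM_\cU.
\end{equation}

\textbf{Step 2.} We claim that $\partial_aK(x,y)\,\partial_b'K(x',y')=0$ for all arguments. After decomposing the arguments into blocks, we may assume that $ax,y,x,a^*y$ have left supports under a sum $F$ of four blocks. Likewise we may assume that $x'b,y',x',y'b^*$ have right supports under a sum $E$ of four blocks. Choose blocks $f\perp F$ and $e\perp E$.

Apply (B1) to $e$. By \eqref{mixed}, $\partial_aK(x,y)=\sum_r\partial_aK(xv_r,yv_r)$. This is a sum of terms $\pm K(\xi,\xi')$ with $\xi,\xi'\in FL_pe$. In the same way, $\partial_b'K(x',y')$ is a sum of terms $\pm K(\eta,\eta')$ with $\eta,\eta'\in fL_pE$. Since $\xi'\perp\eta$, we have $K(\xi,\xi')K(\eta,\eta')=0$, which proves the claim.

The set of values of all the $\partial_aK$ is closed under adjoints up to sign, and so is the set of values of all the $\partial_b'K$. Let $z\in\cN_\cU$ be the supremum of the supports of the values of all the $\partial_aK$. Then
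\begin{equation}\label{zz}
\partial_aK=z(\partial_aK)z,\qquad\partial_b'K=z^\perp(\partial_b'K)z^\perp .
\end{equation}

\textbf{Step 3.} Suppose that each of the two supports of $x$ lies under a sum of two blocks. By (B2), there are unitaries $u,v$ with $vxu\perp x$. By \eqref{zz}, the element
$$K(x)-K(vxu)=-\partial_vK(x,vx)-\partial_u'K(vx,vxu)$$
commutes with $z$. Its positive part is $K(x)$, so $K(x)$ commutes with $z$.

By polarization, $zK(x,y)z^\perp=0$ whenever $x$ and $y$ each lie in one of the spaces $f_kL_pf_l$. By linearity this holds for all $x,y$. Put $T_+=zT$ and $T_-=z^\perp T$. Then \eqref{S1} holds, $K=K_++K_-$, and \eqref{zz} gives the first identities in \eqref{S2} and \eqref{S3}.

For the second identity in \eqref{S2}, it suffices to show that $K_+(fx)K_+(f^\perp y)=0$ for every projection $f\in\cM_\cU$. Take $(v_r)$ and $(v_s')$ from (B1) for the blocks $f_1$ and $f_2$. Then
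$$K_+(fx)\le\sum_rK(fxv_r),\qquad K_+(f^\perp y)\le\sum_sK(f^\perp yv_s').$$
Since $fxv_r\perp f^\perp yv_s'$, the two sums have orthogonal supports. The second identity in \eqref{S3} is proved symmetrically.
\end{proof}

We record some consequences of \eqref{S1}--\eqref{S3}, valid for any splitting. We have $K=K_++K_-$ and $\norm x_p^p=\norm{T_+x}_p^p+\norm{T_-x}_p^p$. For internal unitaries $u,v$,
$$K_+(xu)=K_+(x),\qquad K_-(vx)=K_-(x),\qquad\norm{T_\pm(vxu)}_p=\norm{T_\pm x}_p .$$
Let $f$ be an internal projection and $v$ an internal unitary with $vfv^*\perp f$. Then
\begin{equation}\label{formula}
K_+(x)=\big(K(x)-K(vx)\big)^+\ \text{ if }x=fx,\qquad K_-(x)=\big(K(x)-K(xv^*)\big)^+\ \text{ if }x=xf.
\end{equation}
Indeed, $K(x)-K(vx)=K_+(x)-K_+(vx)$, and the two terms on the right are orthogonal. The second formula is symmetric.

Finally, $x\mapsto T(x^*)^*$ has the splitting $x\mapsto T_\pm(x^*)^*$. On matrix algebras, $x\mapsto T(x^t)$ has the splitting $x\mapsto T_\mp(x^t)$, with the two parts interchanged.

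\section{Almost isometries on matrix algebras}\label{s4}

In this section $T:S_p^n\to L_p(\cN)$ is an asymptotic isometry with a splitting. Both $n=n_j\ge2$ and $\cN=\cN_j$ may vary arbitrarily with $j$.

For $p<2$ we first reduce everything to rank one matrices. Fix a unit vector $\xi_0\in\mathbb C^n$. For each unit vector $\xi$, choose a unit vector $\xi'\perp\xi$, and put
$$h_+(\xi)=\big(K(\xi\xi_0^*)-K(\xi'\xi_0^*)\big)^+,\qquad h_-(\xi)=\big(K(\xi_0\xi^*)-K(\xi_0\xi'^*)\big)^+ .$$
As in \eqref{formula}, in the limit we have $K_+(\xi\eta^*)=h_+(\xi)$ and $K_-(\xi\eta^*)=h_-(\eta)$ for all unit vectors $\xi,\eta$. So there is $\theta\in[0,1]$ such that, uniformly in $\xi$ and $\eta$,
\begin{equation}\label{rankone}
\begin{gathered}
\norm{K(\xi\eta^*)-h_+(\xi)-h_-(\eta)}_q=o(1),\\
\norm{h_+(\xi)}_q^q=\theta+o(1),\qquad\norm{h_-(\eta)}_q^q=1-\theta+o(1).
\end{gathered}
\end{equation}

\begin{lemma}\label{add}
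Let $p<2$, and let $x=\sum_ks_k\xi_k\eta_k^*$ be a singular value decomposition. In the limit,
$$K_+(x)=\sum_ks_k^2h_+(\xi_k),\qquad K_-(x)=\sum_ks_k^2h_-(\eta_k),\qquad\norm{K_+(x)}_q^q=\theta\norm x_p^p .$$
\end{lemma}

\begin{proof}
We may assume that $\norm x_p=1$.

\textbf{Step 1.} Put $B=\sum_ks_k^2K(\xi_k\eta_k^*)$. We show that $K(x)=B$ in the limit. By (P1), $\tr B^q\le1+o(1)$.

For a choice of signs $\epsilon$, let $x_\epsilon=\sum_k\epsilon_ks_k\xi_k\eta_k^*$. Then $B$ is the average of the $K(x_\epsilon)$. Hence $Tx_\epsilon=B^{1/2}c_\epsilon$ with $c_\epsilon\in\cN$, where the average of the $c_\epsilon c_\epsilon^*$ is the support of $B$. So for each $j$ we can choose $\epsilon$ such that $w=B^{q/2}c_\epsilon$ satisfies $\norm w_2^2\le\tr B^q$.

Put $a=B^{(1-q)/2}$ and $1/r=1/p-1/2$, so that $a^r=B^q$. In the limit,
$$Tx_\epsilon=aw,\qquad\norm a_r\le1,\qquad\norm w_2\le1,\qquad\norm{aw}_p=1 .$$
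Choose $b$ in the unit ball of $L_{p'}(\cN_\cU)$ with $\tr(baw)=1$. Equality in the Cauchy--Schwarz inequality gives $w=ab^*$, and so $\tr(a^2b^*b)=1$.

If $p>1$, uniqueness of the norming functional of $a^2\in L_{r/2}$ gives $b^*b=a^{r-2}$. If $p=1$, then $r=2$ and $b^*b\le1$, which gives $ab^*ba=a^2$. In both cases $ww^*=B^q$, and therefore $K(x_\epsilon)=B$. Finally, $K(x_\epsilon)=K(x)$ in the limit by (P2), since the parts of $x$ corresponding to the two signs are disjoint.

\textbf{Step 2.} Write $h_\pm(x)$ for the two sums in the statement. By Step 1, \eqref{rankone} and (P1), in the limit
$$K(x)=h_+(x)+h_-(x),\qquad\norm{h_+(x)}_q^q\le\theta,\qquad\norm{h_-(x)}_q^q\le1-\theta .$$
Suppose that $x$ has rank at most $n/2$. Choose a unitary $v$ moving the left support of $x$ to an orthogonal projection. Since $h_-(vx)=h_-(x)$, formula \eqref{formula} gives $K_+(x)=(h_+(x)-h_+(vx))^+$. So $K_+(x)\le Ph_+(x)P$, where $P$ is the support of $K_+(x)$. In particular $\norm{K_+(x)}_q^q\le\theta$. Symmetrically, $\norm{K_-(x)}_q^q\le1-\theta$.

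These two numbers add up to $1$, so equality holds throughout. By (P3), $Ph_+(x)=h_+(x)$, and then $K_+(x)=h_+(x)$. Hence also $K_-(x)=h_-(x)$.

In general, divide the singular value decomposition into three parts of rank at most $n/2$. Both $K_\pm$ and $h_\pm$ are additive over these parts.
\end{proof}

The next proposition is the key step. The number of vectors in it is not assumed to be bounded as $j$ varies.

\begin{proposition}\label{transfer}
Let $f\in\MM_n$ be a projection and $v$ a unitary with $vfv^*\perp f$. For $x\in fS_p^n$, put $H(x)=(K(x)-K(vx))^+$. Let $(x_i)$ be a finite family in $fS_p^n$ with $\sum_i\norm{x_i}_p^p\le1$. If $g$ is an internal contraction with $gT_+(\bar x)=0$, then
\begin{equation}\label{concl}
\sum_i\norm{gH(x_i)^{1/2}}_p^p=o(1).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{formula}, $H(x)=K_+(x)$ in the limit for every sequence $x\in fS_p^n$. Below, rows over $L_p(\cN)$ are regarded as elements of $L_p(\MM_d(\cN))$ for a suitable $d=d_j$.

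\textbf{Case 1: $p>2$.} Take orthogonal projections $e_1,e_2\in\MM_n$ of rank $\lfloor n/2\rfloor$. For $s=1,2$, choose $v_{s1},v_{s2},v_{s3}\in\MM_ne_s$ with $\sum_rv_{sr}v_{sr}^*=1$. Define the row
$$V_s(x)=n^{-1/2}\big(T(xe_{kl}v_{sr})\big)_{k,l,r}.$$
Then $V_s(xb)=V_s(x)(b\otimes1)$. With $du$ the Haar probability measure on $U(n)$, we have
$$P_s(x):=V_s(x)V_s(x)^*=\int\sum_rK(xuv_{sr})\,du .$$
Put $D_s(x,u)=\sum_rK(xuv_{sr})-H(x)$. For all sequences $x\in fS_p^n$ and $u\in U(n)$, identity \eqref{S2} shows that, in the limit,
\begin{equation}\label{D}
D_s(x,u)=\sum_rK_-(xuv_{sr})\ge0 .
\end{equation}
By \eqref{unif}, the negative part of $D_s(x,u)$ has norm $o(1)\norm x_p^2$, uniformly in $x$ and $u$. Since $q>1$, we may integrate this estimate. We obtain
$$H(x)\le P_s(x)+R(x),\qquad R(x)\ge0,\qquad\norm{R(x)}_q=o(1)\norm x_p^2 .$$
Let $g'$ be any internal contraction. Lemma \ref{ECL}, applied to $g'V_s$, gives
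\begin{equation}\label{gs}
\sum_i\norm{g'H(x_i)^{1/2}}_p^p\le2^q\sum_i\norm{g'V_s(x_i)}_p^p+o(1)\le2^q\norm{g'P_s(\bar x)^{1/2}}_p^p+o(1).
\end{equation}

In the limit, $P_s(\bar x)=K_+(\bar x)+B_s$, where $B_s=\int D_s(\bar x,u)\,du\ge0$. We claim that $B_2\perp P_1(\bar x)$.

We use the following observation. Let $A(u)$ be uniformly bounded continuous $L_q$-valued functions on $U(n)$, and let $C\in L_q(\cN_\cU)$ be positive. Suppose that, for every sequence $u$, the limit $A(u)$ is positive and orthogonal to $C$. Then $\int A(u)\,du$ is orthogonal to $C$ in the limit. Indeed, $\tr(A(u)C^{q-1})=o(1)$ uniformly in $u$. So the positive element $\int A(u)\,du$ has zero pairing with $C^{q-1}$.

By \eqref{D}, \eqref{S1} and \eqref{S3}, the element $D_2(\bar x,u)$ is orthogonal to $\sum_rK(\bar xu'v_{1r})$ for all sequences $u,u'$. Applying the observation once in $u$ and once in $u'$ proves the claim.

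By Lemma \ref{internal}, there is an internal positive contraction $c$ with $cP_1(\bar x)=0$ and $cB_2=B_2$. In particular $cK_+(\bar x)=0$. Therefore
$$gcP_1(\bar x)=0,\qquad g(1-c)P_2(\bar x)=gK_+(\bar x)=0 .$$
Apply \eqref{gs} to $g'=gc$ with $s=1$, and to $g'=g(1-c)$ with $s=2$. Together these give \eqref{concl}.

\textbf{Case 2: $p<2$.} Expand each $x_i$ by its singular value decomposition. By Lemma \ref{add}, \eqref{unif} and (P1), it suffices to prove that
\begin{equation}\label{red}
\sum_k\lambda_k\norm{gh_+(\xi_k)^{1/2}}_p^p=o(1).
\end{equation}
Here the $\xi_k$ run through the left singular vectors of all the $x_i$, and the $\lambda_k$ are the $p$-th powers of the corresponding singular values. Thus $\sum_k\lambda_k\xi_k\xi_k^*=\bar x^p$.

Let $(\omega_l)$ be the standard basis of $\mathbb C^n$, and define the row $V(x)=(T(x\omega_l\xi_0^*))_l$. Then $V(xb)=V(x)b$. In particular, $V(x)V(x)^*$ does not depend on the choice of the orthonormal basis. Using the eigenvectors of $\bar x$, together with \eqref{rankone} and Lemma \ref{add}, we find that in the limit
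$$V(\bar x)V(\bar x)^*=K_+(\bar x)+\norm{\bar x}_2^2\,h_-(\xi_0).$$
The two summands are orthogonal by \eqref{S1}. Choose an internal positive contraction $c$ with $cK_+(\bar x)=K_+(\bar x)$ and $ch_-(\xi_0)=0$, and put $c_1=(1-g^*g)c$. Then $c_1V(\bar x)V(\bar x)^*c_1^*=K_+(\bar x)$ in the limit.

Note that $V(\xi\xi^*)V(\xi\xi^*)^*=K(\xi\xi_0^*)$. So Lemmas \ref{add} and \ref{ECL}, followed by \eqref{rankone}, give
$$\theta\sum_k\lambda_k=\norm{c_1V(\bar x)}_p^p+o(1)\le\sum_k\lambda_k\norm{c_1h_+(\xi_k)^{1/2}}_p^p+o(1).$$
Consider $y=(\lambda_k^{1/p}h_+(\xi_k)^{1/2})_k$ as an element of $L_p(\ell_\infty\bar\otimes\cN)$. We have $\norm y_p^p=\theta\sum_k\lambda_k+o(1)$. Hence $\norm{c_1y}_p=\norm y_p$ in the ultraproduct of these spaces. By (P3), first $cy=y$ and then $(1-g^*g)y=y$. So $gy=0$, which is \eqref{red}.
\end{proof}

We can now implement the module structure by a completely positive map.

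\begin{proposition}\label{ucp}
Suppose that $T_+$ and $T_-$ are ultraproducts of bounded sequences of linear maps, denoted by the same symbols. Then there are u.c.p.\ maps $\Psi:\MM_n\to\cN$ such that
$$\norm{T_+(xb)-T_+(x)\Psi(b)}_p\le o(1)\norm x_p\norm b_\infty,\qquad x\in S_p^n,\ b\in\MM_n .$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} Define a row $V(x)$ of length $d$ by
$$V(x)=n^{-1/2}\big(T_+(xe_{kl})\big)_{k,l}\quad(p>2),\qquad V(x)=\big(T_+(x\omega_l\xi_0^*)\big)_l\quad(p<2).$$
Then $V(xb)=V(x)\pi(b)$ for a unital $*$-homomorphism $\pi:\MM_n\to\MM_d$.

We claim that $V(x)V(x)^*=K_+(x)$ in the limit. For $p>2$, the left side is $\int K_+(xu)\,du$, so the claim follows from \eqref{S2}, \eqref{unif} and the triangle inequality in $L_q$. For $p<2$, the left side is $\sum_ks_k^2K_+(\xi_k\xi_0^*)$, where $x=\sum_k s_k\xi_k\eta_k^*$. The claim then follows from (P1) and Lemma \ref{add}.

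By polarization and (P4), for any finitely many $x$ there is one contraction $w$ in the limit algebra with $V(x)=T_+(x)w$. By Lemma \ref{internal}, $w$ can be taken to be an internal row contraction.

\textbf{Step 2.} We show that one row contraction $W$ over $\cN$ satisfies
\begin{equation}\label{W}
\norm{T_+(x)W-V(x)}_p\le o(1)\norm x_p\qquad\text{for all }x\in S_p^n.
\end{equation}
Put $Y_+(x)=2^{-1/2}[\,T_+(x),\,V(x)\,]$ and
$$Y(x)=Y_+(x)\oplus T_-(x)\in L_p(\MM_{d+1}(\cN)\oplus\cN).$$
By Step 1, $Y$ is an asymptotic isometry, and its two summands form a splitting.

Write $1\in\MM_n$ as a sum of three projections $e_s$ of rank at most $n/2$. It suffices to prove \eqref{W} for $x\in\bigcup_sS_p^ne_s$. By the minimax theorem, it is enough to consider finite families $(x_{si})_i\subset S_p^ne_s$ with $\sum_{s,i}\norm{x_{si}}_p^p\le1$, and to find a row contraction $W$ with
\begin{equation}\label{Wfam}
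\sum_{s,i}\norm{T_+(x_{si})W-V(x_{si})}_p^p=o(1).
\end{equation}
By Step 1, there is an internal row contraction $W$ with $T_+(x)W=V(x)$ for the three vectors $x=(\sum_i|x_{si}|^p)^{1/p}$. Define a contraction $g$ by
$$g^*=2^{-1/2}\begin{pmatrix}W\\-1_d\end{pmatrix},\qquad\text{so that}\qquad Y_+(x)g^*=\tfrac12\big(T_+(x)W-V(x)\big).$$
Apply Proposition \ref{transfer} to the map $x\mapsto Y(x^*)^*$, the contraction $g$, and each family $(x_{si}^*)_i$. By \eqref{formula} and \eqref{unif}, the function $H$ for this map satisfies
$$\norm{H(x^*)-Y_+(x)^*Y_+(x)}_q=o(1)\norm x_p^2,\qquad x\in S_p^ne_s.$$
So \eqref{concl} yields \eqref{Wfam}, and \eqref{W} follows.

\textbf{Step 3.} In the limit, $\norm{T_+(x)W}_p=\norm{V(x)}_p=\norm{T_+(x)}_p$. Hence $T_+(x)WW^*=T_+(x)$ by (P3). Fix a state $\psi$ on $\MM_n$, and put
$$\Psi(b)=W\pi(b)W^*+\psi(b)(1-WW^*).$$
Then $\Psi$ is u.c.p., and in the limit
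$$T_+(x)\Psi(b)=V(xb)W^*=T_+(xb)WW^*=T_+(xb).\qedhere$$
\end{proof}

\section{Almost isometries on Araki--Woods factors}\label{s5}

We use the notation of Section \ref{sAW}. For a map $\pi$ on $\cA\oplus\cA^\op$, we write $\pi_+$ and $\pi_-$ for its restrictions to the two summands.

We shall take cluster points of bounded sequences of maps into $L_p$. For $p>1$ these are pointwise weak cluster points. For $p=1$ we take a pointwise weak$^*$ cluster point in the bidual and compose it with the canonical projection onto the normal part. That projection is a contractive bimodule map which fixes $L_1$. So in both cases, module identities and norm estimates pass to cluster points.

\begin{lemma}\label{standard}
Let $\pi,\sigma:\cA\oplus\cA^\op\to\tN$ be $*$-homomorphisms into a von Neumann algebra. Let $S_\pm:L_p(\cM)\to L_p(\tN)$ be bounded linear maps such that, for $a,b\in\cA$,
\begin{equation}\label{mod}
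S_+(axb)=\pi_+(a)S_+(x)\sigma_+(b),\qquad S_-(axb)=\pi_-(b)S_-(x)\sigma_-(a).
\end{equation}
Put $S=S_++S_-$. Then $\norm{Sx}_p=c\norm x_p$ for some constant $c$, and there is a contraction $Q:L_p(\tN)\to L_p(\cM)$ with $QS=c\cdot\mathrm{id}$.
\end{lemma}

\begin{proof}
Identify $X_m$ with $S_p^n$, and put $y_\pm=S_\pm(e_{11})$. By \eqref{mod},
$$S(x)=R\big((x\otimes y_+)\oplus(x^t\otimes y_-)\big)C,\qquad x\in X_m .$$
Here $R$ is the row with entries $\pi_+(e_{k1})$ and $\pi_-(e_{1k})$, and $C$ is the column with entries $\sigma_+(e_{1k})$ and $\sigma_-(e_{k1})$. Both are partial isometries, and $R^*R$ and $CC^*$ dominate the left and right supports of the middle factor.

So $\norm{Sx}_p=c\norm x_p$ on $X_m$, where $c^p=\norm{y_+}_p^p+\norm{y_-}_p^p$. The constant does not depend on $m$, since the $X_m$ increase.

Now compress $R^*(\cdot)C^*$ to its two diagonal corners, and transpose the matrix leg of the second one. Then apply, in the $\tN$ leg, a norming functional of $y_+\oplus y_-$. This gives a contraction $Q_m:L_p(\tN)\to X_m$ with $Q_mS=c\cdot\mathrm{id}$ on $X_m$. Let $Q$ be a cluster point of $(Q_m)$.
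\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $\cM=\mathbb C$ is trivial. Arguing by contradiction, it suffices to consider maps $T_j:L_p(\cM_j)\to L_p(\cN_j)$ as in the theorem with $\varepsilon_j\to0$, and to prove (1)--(3) with $\delta=o(1)$. Take a splitting $T=T_++T_-$ from Proposition \ref{split}. For any sequence of levels it restricts to a splitting on the spaces $X_m$, so Section \ref{s4} applies.

\textbf{Step 1.} We find an internal positive contraction $z$ with
\begin{equation}\label{zint}
zT_+=T_+,\qquad zT_-=0 .
\end{equation}
For $x\in f_lX$ and $x'\in Xf_l$, put
$$H_l(x)=\big(K(x)-K(u_lx)\big)^+,\qquad H_l'(x')=\big(K(x')-K(x'u_l)\big)^+ .$$
By \eqref{formula}, it suffices to find $0\le z\le1$ such that
\begin{equation}\label{zcond}
\norm{(1-z)H_l(x)^{1/2}}_p^p=o(1),\qquad\norm{zH_l'(x')^{1/2}}_p^p=o(1),
\end{equation}
uniformly in $l$ and in unit vectors $x,x'$. By the minimax theorem, it is enough to treat convex combinations of these quantities.

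Such a combination is given by finite families $(x_{li})_i\subset f_lX_m$ and $(x_{li}')_i\subset X_mf_l$ at some level $m=m_j$, whose norms have $p$-th powers summing to $1$. Put
$$\bar x_l=\Big(\sum_i|x_{li}^*|^p\Big)^{1/p},\qquad\bar x_l'=\Big(\sum_i|x_{li}'|^p\Big)^{1/p}.$$
By \eqref{S1} and Lemma \ref{internal}, there is an internal positive contraction $z$ with $(1-z)T_+(\bar x_l)=0$ and $zT_-(\bar x_l')=0$ for all eight values of $l$. Apply Proposition \ref{transfer} to $T$ with $g=1-z$, and to $x\mapsto T(x^t)$ with $g=z$. It shows that the combination is $o(1)$. This proves \eqref{zcond}, and hence \eqref{zint}.

The same argument for $x\mapsto T(x^*)^*$ gives an internal positive contraction $z'$ with $T_+z'=T_+$ and $T_-z'=0$. From now on we represent $T_+$ and $T_-$ by the linear maps $zT$ and $(1-z)T$.

\textbf{Step 2.} Apply Proposition \ref{ucp} on $X_m$ to $T$, and to the three maps obtained from $T$ by taking adjoints and transposes. The sequence of levels is arbitrary, so the errors are $o(1)$ uniformly in $m$.

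For each $j$, take pointwise $\sigma$-weak cluster points as $m\to\infty$. We obtain u.c.p.\ maps $\Phi_+,\Psi_+:\cA\to\cN$ and $\Phi_-,\Psi_-:\cA^\op\to\cN$ such that, in the limit,
\begin{align*}
T_+(ax)&=\Phi_+(a)T_+(x),&T_+(xb)&=T_+(x)\Psi_+(b),\\
T_-(xb)&=\Phi_-(b)T_-(x),&T_-(ax)&=T_-(x)\Psi_-(a)
\end{align*}
for all bounded sequences $a,b\in\cA$ and $x\in L_p(\cM)$. Define u.c.p.\ maps on $\cA\oplus\cA^\op$ by
\begin{align*}
\Phi(a\oplus b)&=z^{1/2}\Phi_+(a)z^{1/2}+(1-z)^{1/2}\Phi_-(b)(1-z)^{1/2},\\
\Psi(b\oplus a)&=z'^{1/2}\Psi_+(b)z'^{1/2}+(1-z')^{1/2}\Psi_-(a)(1-z')^{1/2}.
\end{align*}
In the limit,
\begin{equation}\label{PhiPsi}
\Phi(a\oplus b)Tx=T_+(ax)+T_-(xb),\qquad Tx\,\Psi(b\oplus a)=T_+(xb)+T_-(ax).
\end{equation}

\textbf{Step 3.} We use Stinespring's theorem over $\cN$ \cite{Paschke}. It provides an algebra $\tN=\cN\bar\otimes B(\cH)$ and $*$-homomorphisms $\pi,\sigma:\cA\oplus\cA^\op\to\tN$ such that, with $e=1\otimes e_{00}$,
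$$e\le\pi(1),\qquad e\le\sigma(1),\qquad e\pi(\cdot)e=\Phi,\qquad e\sigma(\cdot)e=\Psi .$$
Let $u,v\in\cA$ be unitaries. By \eqref{PhiPsi}, in the limit $e\pi(u\oplus v)Tx=T_+(ux)+T_-(xv)$. The right side has norm $\norm x_p=\norm{\pi(u\oplus v)Tx}_p$. So (P3) gives
\begin{equation}\label{pi}
\pi(u\oplus v)Tx=T_+(ux)+T_-(xv).
\end{equation}
Comparing $v$ with $-v$, we get $\pi_+(u)Tx=T_+(ux)$ and $\pi_-(v)Tx=T_-(xv)$. In particular $\pi_\pm(1)T=T_\pm$. The same reasoning applies to $\sigma$. Therefore, by \eqref{unif}, the maps
$$x\mapsto\pi_+(u)^*T_+(uxv)\sigma_+(v)^*,\qquad x\mapsto\pi_-(v)^*T_-(uxv)\sigma_-(u)^*$$
are within $o(1)$ of $T_+$ and $T_-$ in operator norm, uniformly in $u$ and $v$.

Average these maps over $u,v\in U(\cA_m)$, and take cluster points as $m\to\infty$. The resulting maps $S_\pm$ satisfy \eqref{mod}, and $S=S_++S_-$ satisfies $\norm{S-T}=o(1)$. By Lemma \ref{standard}, $S$ is $c$ times an isometry, and necessarily $c=1+o(1)$. This proves (1).

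With $Q$ as in Lemma \ref{standard}, we have $\norm{QT-\mathrm{id}}=o(1)$. So $T(QT)^{-1}Q$, restricted to $L_p(\cN)$, is a projection onto the range of $T$ of norm $1+o(1)$. This proves (2).

\textbf{Step 4.} Suppose that the maps $T_j$ are surjective. For $c\in\tN e$, the norm $\norm c_\infty$ equals the norm of left multiplication by $c$ on $L_p(\cN)$. So \eqref{pi} shows that $\norm{(1-e)\pi(w)e}_\infty=o(1)$, uniformly over unitaries $w\in\cA\oplus\cA^\op$. Hence $\norm{[e,\pi(w)]}_\infty=o(1)$ as well.

We now use a standard argument from the perturbation theory of hyperfinite algebras. Average $\pi(w)e\pi(w)^*$ over the unitary groups of $\cA_m\oplus\cA_m^\op$, and take a $\sigma$-weak cluster point. This is a self-adjoint element within $o(1)$ of $e$ that commutes with the range of $\pi$. Its spectral projection $e_1$ for the interval $(1/2,\infty)$ has the same two properties. In the same way we obtain a projection $e_2$, within $o(1)$ of $e$, commuting with the range of $\sigma$. There are unitaries $U_1,U_2\in\tN$ within $o(1)$ of $1$ such that $U_ke_kU_k^*=e$.

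The maps $e_1S_\pm(\cdot)e_2$ still satisfy \eqref{mod}. By Lemma \ref{standard}, the map $U_1e_1S(\cdot)e_2U_2^*$ is therefore a multiple of an isometry. It takes values in $eL_p(\tN)e=L_p(\cN)$. It is within $o(1)$ of the isomorphism $T$, so it is surjective. Normalizing it proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{BM}]
By Theorem \ref{main}(3), the spaces $L_p(\cM)$ and $L_p(\cN)$ are isometric if $\varepsilon_p$ is small enough. By Sherman's theorem \cite{Sherman}, for $1\le p<\infty$, $p\ne2$, von Neumann algebras with isometric $L_p$-spaces are Jordan $*$-isomorphic. Since $\cM$ is a factor, $\cN$ is $*$-isomorphic to $\cM$ or to $\cM^\op$. Transposition in eigenbases of the states $\varphi_k$ shows that $\cM^\op\cong\cM$.
\end{proof}

\section{Final remarks}

\begin{remark}
If $\cN=B(\cH_0)$, then the amplification in Theorem \ref{main}(1) is again a type $I$ factor. So an almost isometry between Schatten classes is, after enlarging the target Hilbert space, close to an isometry. On $S_p^n$ this isometry has the form $x\mapsto R((x\otimes y_+)\oplus(x^t\otimes y_-))C$ found in Lemma \ref{standard}, and the error does not depend on $n$.
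\end{remark}

\begin{remark}
The restriction $p\ne2$ is necessary in Corollary \ref{BM}, because all separable infinite-dimensional $L_2$-spaces are isometric. Our use of ultraproducts gives no explicit formula for $\varepsilon(p,\delta)$. We have also not determined whether the amplification in Theorem \ref{main}(1) can always be removed for non-surjective maps.
\end{remark}

\begin{remark}
Hyperfiniteness of $\cM$ is used in the construction of the exact module maps in Section \ref{s4} and in the averaging arguments of Section \ref{s5}. We do not know whether Theorem \ref{main} holds for non-injective $II_1$ factors, or for symmetric operator spaces other than $L_p$.
\end{remark}

\end{document}
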